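\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,fullpage}
\usepackage{amsmath,amssymb,amsthm,slashed,cite}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks[3]
\def\ub{{\underline{u}}}
\def\Lb{{\underline{L}}}
\def\Db{\underline{D}}
\def\Xb{\underline{X}}
\def\Zb{\underline{Z}}
\def\Eb{\underline{E}}
\def\yb{\underline{y}}
\def\fb{\underline{f}}
\def\pb{\underline{p}}
\def\mub{\underline{\mu}}
\def\etab{\underline{\eta}}
\def\chib{\underline{\chi}}
\def\omb{\underline{\omega}}
\def\K{\mathbf{K}}
\def\Kc{\check{\mathbf{K}}}
\def\g{\mathbf{g}}
\def\Ga{\Gamma}
\def\Gag{\Gamma_g}
\def\Gab{\Gamma_b}
\def\Om{\Omega}
\def\om{\omega}
\def\ga{\gamma}
\def\de{\delta}
\def\La{\Lambda}
\def\Si{\Sigma}
\def\ep{\varepsilon}
\def\nab{\nabla}
\def\pr{\partial}
\def\les{\lesssim}
\def\fa{\mathfrak{a}}
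\def\fbb{\mathfrak{b}}
\def\BB{\mathcal{B}}
\def\PP{\mathcal{P}}
\def\Sop{\mathcal{S}}
\def\II{\mathcal{I}}
\def\JJ{\mathcal{J}}
\def\FF{\mathcal{F}}
\def\GG{\mathcal{G}}
\def\NN{\mathcal{N}}
\def\VV{\mathcal{V}}
\def\kk{\mathcal{K}}
\def\mo{\mathcal{O}}
\def\mr{\mathcal{R}}
\def\out{\mathrm{out}}
\def\inn{\mathrm{in}}
\def\blk{\mathrm{bulk}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sdiv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\Scal}{Scal}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rk}[thm]{Remark}
\newtheorem{df}[thm]{Definition}
\title{Exterior stability of Minkowski spacetime with borderline energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
In 2024, Shen proved that Minkowski spacetime is stable outside an outgoing null cone for initial data with borderline pointwise decay. We show that this requires neither pointwise decay of the derivatives of the metric nor a bound on the curvature tensor. It is enough that, on each annulus $R\le|x|\le 2R$, the $L^2$ energy of $\pr g$, of $k$, and of three of their angular derivatives be a small multiple of $R$. The curvature of such data can grow at any rate. The theorem has no global counterpart, since arbitrarily small data in this class can form a trapped surface in the interior. We also show that exterior stability can fail outside every compact set if the angular derivatives are omitted, or if the decay is logarithmically weaker than borderline.
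\end{abstract}

\section{Introduction}
\subsection{The vacuum equations and their Cauchy problem}
We study Lorentzian $4$--manifolds $(\mathcal M,\g)$ which solve the Einstein vacuum equations
\begin{equation}\label{EVE}
\mathbf{Ric}(\g)=0.
\end{equation}
An initial data set $(\Si_0,g,k)$ consists of a Riemannian $3$--manifold and a symmetric $2$--tensor subject to the constraints
\[
\Scal(g)=|k|^2-(\tr k)^2,\qquad \sdiv k=d\tr k.
\]
All data in this paper are smooth, so they have a unique maximal globally hyperbolic development \cite{cb,cbg}. The Euclidean data $(\mathbb R^3,e,0)$ produce Minkowski spacetime.

Let $K\subset\Si_0$ be compact. The exterior stability problem asks when the future development of $\Si_0\setminus K$ resembles the exterior of a Minkowskian light cone, and in particular when its outgoing null cones are complete.

\subsection{Previous works}
The global stability of Minkowski spacetime is due to Christodoulou and Klainerman \cite{CK}. Klainerman and Nicol\`o \cite{KN} treated the exterior problem with a double null foliation. Among the later proofs we mention those of Lindblad and Rodnianski \cite{LiRo}, Hintz and Vasy \cite{HV}, and Shen \cite{Shen22}.

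The decay required of the data was lowered by Bieri \cite{Bieri}, and then to an arbitrary positive power by Shen \cite{Shen23}. Luk, Oh and Warnick \cite{LOW} gave another proof in that range. Shen reached the borderline rate in the exterior in \cite{Shen24}, and globally, under an additional integrability condition, in \cite{Shen26}. Data with borderline decay are constructed in \cite{SW,ChKl1}.

A second line of work concerns metrics which are regular only along the spheres of a double null foliation. Luk and Rodnianski \cite{LR1,LR2} solved the local characteristic problem when the connection is merely square integrable in the null directions, and Luk \cite{Luk} used related estimates to construct weak null singularities. Angelopoulos \cite{Ang} obtained semi-global versions of such constructions from characteristic data. Here we work at this regularity for the Cauchy problem, in the whole exterior region, and at the borderline scaling.

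\subsection{Stability with borderline decay in \texorpdfstring{\cite{Shen24,Shen26}}{earlier work}}
\begin{df}
Let $s<3$ and $q\in\mathbb N$. The data are \emph{$(s,q)$--asymptotically flat of size $\ep_0$} on $\Si_0\setminus K=\{|x|>R_0\}$ if, on this set,
\[
\sum_{l\le q+1}|x|^{l}|\pr^l(g-e)|+\sum_{l\le q}|x|^{l+1}|\pr^lk|\le\ep_0|x|^{-\frac{s-1}{2}}.
\]
\end{df}
The borderline case $s=1$ is the one which is invariant under scaling.
\begin{thm}[Shen \cite{Shen24}]\label{thmS1}
Let the data be $(1,3)$--asymptotically flat of sufficiently small size on $\Si_0\setminus K$. Then the future development of $\Si_0\setminus K$ has a double null foliation whose outgoing cones are complete.
\end{thm}
\begin{thm}[Shen \cite{Shen26}]\label{thmS2}
Let $(\mathbb R^3,g,k)$ be maximal. Assume that $\langle x\rangle^l\pr^l(g-e)$ for $l\le3$, and $\langle x\rangle^{l+1}\pr^lk$ for $l\le 2$, are sufficiently small in $L^\infty\cap L^2(\langle x\rangle^{-3}dx)$. Then the development is future causally geodesically complete.
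\end{thm}
In both theorems the initial curvature is $O(\ep_0|x|^{-2})$, and so is at least one of its weighted derivatives.

\subsection{Rough version of the main theorem}
Let $O^I$ denote a product of $|I|$ rotation fields $x^i\pr_j-x^j\pr_i$, acting on Cartesian components. We measure the data by the ratio of energy to radius,
\begin{equation}\label{defJ}
\JJ^2:=\sup_{R\ge R_0}\frac1R\sum_{|I|\le3}\int_{R\le|x|\le2R}\left(\frac{|O^I(g-e)|^2}{|x|^2}+|O^I\pr g|^2+|O^Ik|^2\right)dx.
\end{equation}
\begin{thm}[Main theorem, first version]\label{rough}
There is $\ep_0>0$ such that the following holds. Let $(\Si_0,g,k)$ be a vacuum initial data set with $\overline{\Si_0\setminus K}=\{|x|\ge R_0\}$ and $\JJ\le\ep_0$. Then:
\begin{itemize}
\item the maximal future development of $\Si_0\setminus K$ is covered by a smooth double null foliation whose outgoing cones are complete;
\item the foliation satisfies the scale invariant estimates of Theorem \ref{main}.
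\end{itemize}
The same is true for data which are $(1,2)$--asymptotically flat of size $\ep_0$.
\end{thm}
Both statements follow from Theorem \ref{main}, whose hypothesis is geometric and involves two angular derivatives of the connection.

Theorem \ref{rough} covers the exterior regions of Theorems \ref{thmS1} and \ref{thmS2}. In the radial direction it asks only for $(g,k)\in H^1\times L^2$, where those theorems ask for $C^4\times C^3$ and $C^3\times C^2$. The data may therefore contain, at every scale, incoming and outgoing waves of arbitrarily high frequency which carry a fixed fraction of the radius as mass. The next result shows that this does happen, and that no global stability theorem can contain Theorem \ref{rough}.
\begin{thm}[No global version]\label{collapse}
Let $\ep_0>0$, and let $\varphi:[0,\infty)\to(0,\infty)$ be increasing. There is a complete vacuum data set $(\mathbb R^3,g,0)$, Euclidean in the unit ball and with $\JJ\le\ep_0$ for every $R_0>0$, such that:
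\begin{enumerate}
\item $\limsup_{|x|\to\infty}|\mathrm{Riem}(g)|/\varphi(|x|)=\infty$;
\item its development contains a trapped sphere and is future null geodesically incomplete.
\end{enumerate}
\end{thm}
Shen \cite{Shen26} showed by rescaling one data set that global stability fails for $s<1$. In the exterior problem one is free to enlarge $K$, so a counterexample must persist at infinity. The following one does.
\begin{thm}[Failure below the borderline]\label{below}
There is a vacuum data set $(\mathbb R^3,g,0)$, with $g$ uniformly equivalent to $e$, such that:
\begin{enumerate}
\item $|\pr^lg|\le C_l(\log|x|)^l|x|^{-l}$ for all $l\ge0$ and $|x|\ge2$;
\item the expression \eqref{defJ}, restricted to $I=0$, tends to $0$ as $R_0\to\infty$;
\item there is no compact set $K$ for which the development of $\mathbb R^3\setminus K$ has a smooth double null foliation, issuing from a foliation of $\mathbb R^3\setminus K$ by spheres, with complete outgoing cones.
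\end{enumerate}
\end{thm}
For all $s<1$ and all $q$, these data are $(s,q)$--asymptotically flat of arbitrarily small size outside a large ball. Hence the factor $R^{-1}$ in \eqref{defJ} cannot be replaced by $R^{-1-\de}$, and the rotations cannot be dropped. We do not determine the least number of rotations needed.

\begin{rk}[The method and its sources]
As in \cite{LR1,Luk}, we discard the extreme curvature components and work with the Gauss curvature and the curl of the torsion. The mass aspect functions and the quantity $\varkappa$ below go back to \cite{CK,KN,Chr}. We normalize the incoming expansion by the geodesic generator, as in \cite{Shen24}, and we use the schematic notation of that paper. Norms with a supremum inside an $L^2$ integral appear in \cite{LR1,Luk}. They are combined with $W^{1,4}$ trace estimates and bulk estimates in \cite{Shen26}.

What we add is a way to close the renormalized estimates over infinitely many scales, although the shears are not bounded and nothing is summable over the scales. A single weight, of the type used in \cite{DR,Ali}, absorbs all linear couplings. It also leaves room for a slowly growing factor in every cubic term, except for terms which are quadratic in the flux through the incoming cones. We choose the unknowns so that no growing factor multiplies those terms.

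The mechanism behind Theorem \ref{collapse} is Christodoulou's short pulse \cite{Chr}, which was realized in Cauchy data in \cite{LY,ChKl2}. The point here is that such pulses can be small for $\JJ$.
\end{rk}

\subsection{Structure of the paper}
\begin{itemize}
\item Section \ref{secpre} contains the equations and the estimates on a single sphere.
\item Section \ref{secmain} states the main theorem and reduces it to three intermediate results.
\item Section \ref{secboot} draws the first consequences of the bootstrap assumption.
\item Sections \ref{sechyp}, \ref{sectra} and \ref{seccont} prove the intermediate results.
\item Section \ref{secex} proves Theorems \ref{collapse} and \ref{below}.
\end{itemize}

\section{Preliminaries}\label{secpre}
\subsection{Geometric set-up}
Put $\Si:=\overline{\Si_0\setminus K}$. Let $w:\Si\to[w_0,\infty)$, with $w_0>0$, be a smooth proper function without critical points. We assume that its level sets $S_w$ are spheres and that $S_{w_0}=\pr K$. Let $a:=|dw|^{-1}$ and $N:=a\grad w$.

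In the development, let $u$ and $\ub$ be the outgoing and incoming optical functions with $\ub=-u=w/2$ on $\Si$. Their level sets $C_u$ and $\underline C_\ub$ meet in spheres $S(u,\ub)$. We put
\[
r:=\ub-u,\qquad t:=\ub+u,\qquad u_0:=-\frac{w_0}{2},\qquad V(u_1,\ub_1):=\{u\le u_1,\ \ub\le\ub_1,\ t\ge0\}.
\]
We use the same symbol for a region of the $(u,\ub)$--plane and for the corresponding region of spacetime. In the exterior region $\{u\le u_0,\ t\ge0\}$ we have
\[
\ub\le r\le2\ub,\qquad z:=\frac{\ub}{|u|}\ge1.
\]
The null lapse and the null frame are defined by
\[
\g(\grad u,\grad\ub)=-\frac{1}{2\Om^2},\qquad L=\Om e_4=-2\Om^2\grad u,\qquad \Lb=\Om e_3=-2\Om^2\grad\ub.
\]
Thus $L\ub=\Lb u=1$, and $\Om^{-2}L$ is geodesic. Let $\mathbf D$ be the connection of $\g$. For $e_A,e_B$ tangent to the spheres, set
\[
\chi_{AB}=\g(\mathbf D_Ae_4,e_B),\quad \chib_{AB}=\g(\mathbf D_Ae_3,e_B),\quad \eta_A=\tfrac12\g(\mathbf D_3e_4,e_A),\quad\etab_A=\tfrac12\g(\mathbf D_4e_3,e_A).
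\]
On $\Si$ these quantities are determined by the data. Let $\theta$ be the second fundamental form of $S_w$ in $\Si$, and take $k=\mathbf D\mathbf n$, where $\mathbf n$ is the future unit normal. Then $e_4=\mathbf n+N$, $e_3=\mathbf n-N$, and
\begin{equation}\label{dict}
\begin{gathered}
\Om=a,\qquad \chi=k|_{S_w}+\theta,\qquad\chib=k|_{S_w}-\theta,\qquad L\log\Om=a\,k(N,N)+N(a),\\
\eta=\big(d\log a-k(N,\cdot)\big)\big|_{S_w},\qquad \etab=\big(d\log a+k(N,\cdot)\big)\big|_{S_w}.
\end{gathered}
\end{equation}

\subsection{Rescaled quantities and schematic notation}
We write the induced metric of $S(u,\ub)$ as $\slashed g=r^2\ga$. Unless we say otherwise, \emph{all contractions, covariant derivatives $\nab$ and norms on a sphere refer to $\ga$}. Let $\K$ be the Gauss curvature of $\ga$, and let $\Kc:=\K-1$. We denote by $D$ and $\Db$ the Lie derivatives along $L$ and $\Lb$ of covariant tensors on the spheres, \emph{multiplied by $r$}.
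\begin{df}
Define $X$, $\Xb$, $\Zb$ and $\om$ by
\[
\Om\chi=r(\ga+X),\qquad\Om\chib=r(-\ga+\Xb),\qquad \Zb:=\Om^{-1}\Xb,\qquad\om:=D\log\Om.
\]
The null expansions are measured by
\[
y:=r\Om\tr_{\slashed g}\chi-2=\tr X,\qquad \yb:=r\Om^{-1}\tr_{\slashed g}\chib+2=\Om^{-2}(\tr\Xb-2)+2.
\]
We group these quantities as
\[
\Gag:=(X,\om,\etab,\yb),\qquad\Gab:=(\Zb,\eta),\qquad\Ga:=(\Gag,\Gab).
\]
\end{df}
All of them are invariant under scaling and vanish in Minkowski spacetime.

The symbol $(\psi_1\cdots\psi_l)^{(j)}$ denotes a linear combination, with universal coefficients, of contractions of $\nab^{j_1}\psi_1\otimes\dots\otimes\nab^{j_l}\psi_l$ with $\ga$ and its area form, where $j_1+\dots+j_l\le j$. We extend this notation to sums. A list inside a product stands for any of its entries, and $\Om^m$ stands for any integer power with $|m|\le2$. We write
\[
\|\psi\|_n^2:=\sum_{j\le n}\int_S|\nab^j\psi|^2,\qquad\|\psi\|_*^4:=\int_S\big(|\psi|^4+|\nab\psi|^4\big).
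\]
These norms are functions of $(u,\ub)$. The squared norm of a list is the sum of the squared norms of its entries.

\subsection{Hodge operators}
For a $1$--form $\xi$ and a symmetric $2$--tensor $U$, set
\begin{align*}
d_1\xi&:=(\sdiv\xi,\curl\xi),&(\Sop\xi)_{AB}&:=\nab_A\xi_B+\nab_B\xi_A-\Kc\ga_{AB},\\
\BB U&:=\sdiv U-\nab\tr U,&\PP U&:=d_1\BB U.
\end{align*}
The Ricci identity gives $(\BB\Sop\xi)_B=\epsilon_{AB}\nab^A\curl\xi+\nab_B\K+2\K\xi_B$. Hence, for any function $h$,
\begin{equation}\label{PS}
\PP(h\Sop\xi)=h\Delta(\Kc,\curl\xi)+2d_1(h\K\xi)+\big(\nab h\cdot(\nab\xi,\Kc)\big)^{(1)}.
\end{equation}

\subsection{Null structure equations}
\begin{prop}\label{nulls}
Put $Q_0:=\frac12(X_{AB}\Xb^{AB}-y\tr\Xb)$ and $Q:=\frac12(X\Xb+\Xb X)+Q_0\ga$, where $X\Xb$ is the matrix product. Then
\begin{gather}
D\ga=2X,\qquad\Db\ga=2\Xb,\qquad\eta+\etab=2\nab\log\Om,\label{eqga}\\
D\K=\sdiv\BB X-\K y,\qquad\Db\K=\sdiv\BB\Xb-\K\tr\Xb,\label{eqK}\\
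Dy=-y+2\om(2+y)-|X|^2,\qquad\Db\yb=\Om^{-1}\tr\Zb-|\Zb|^2,\label{eqy}\\
D\eta=\BB X+(2+y)\etab,\qquad\Db\etab=\BB\Xb+(\tr\Xb-2)\eta,\label{eqeta}\\
\Db X=\Om^2\big(\Sop\eta+2\eta\otimes\eta-\tfrac12\yb\ga\big)-\Xb+\tfrac12y\ga+Q,\label{eqX}\\
D\Zb=\Om\big(\Sop\etab+2\etab\otimes\etab-\tfrac12\yb\ga\big)+\Om^{-1}\big(X+\tfrac12y\ga\big)+\Om^{-1}Q-\om\Zb,\label{eqZ}\\
\Db\om=\Om^2\big(\Kc+2\eta\cdot\etab-|\etab|^2+\tfrac12\yb\big)-\om-\tfrac12y-Q_0.\label{eqom}
\end{gather}
\end{prop}
\begin{proof}
The identities \eqref{eqga} are standard, and \eqref{eqK} is the variation formula for the Gauss curvature. Let $\beta$ and $\rho$ be the usual curvature components, and let $\zeta=\frac12(\eta-\etab)$. With all operations taken with respect to $\slashed g$, the structure equations of \cite[Chapter 1]{Chr} include
\begin{gather*}
L(\Om^{-1}\tr\chi)=-|\chi|^2,\qquad \Lb L\log\Om=\Om^2(2\eta\cdot\etab-|\etab|^2-\rho),\\
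\mathcal L_L\eta=\Om(\chi\cdot\etab-\beta),\qquad\sdiv\chi-\nab\tr\chi+\chi\cdot\zeta-\tr\chi\,\zeta=-\beta,\\
\mathcal L_\Lb(\Om\chi)_{AB}=\Om^2\big(\nab_A\eta_B+\nab_B\eta_A+2\eta_A\eta_B+\tfrac12(\chi\chib+\chib\chi)_{AB}+\rho\,\slashed g_{AB}\big),\\
r^{-2}\K+\tfrac12\tr\chi\tr\chib-\tfrac12\chi_{AB}\chib^{AB}=-\rho,
\end{gather*}
together with the equations obtained by exchanging $e_3$ and $e_4$. In the rescaled variables, the last equation reads
\[
\Om^2r^2\rho=-\Om^2\big(\Kc+\tfrac12\yb\big)+\tfrac12y+Q_0.
\]
We eliminate $\beta$, its conjugate and $\rho$, and use $Lr=1$ and $\Lb r=-1$. This gives \eqref{eqy}--\eqref{eqom}.
\end{proof}
Note that $\Om^{-1}Q$ is bilinear in $X$ and $\Zb$, with no remaining power of $\Om$. From \eqref{eqga} we also obtain $D\etab=2\nab\om-D\eta$, as well as
\begin{equation}\label{comm}
\begin{aligned}
{[D,\nab]}\psi&=\nab X\cdot\psi,&\qquad r\pr_\ub\int_Sh&=\int_S(Dh+h\tr X),\\
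[\Db,\nab]\psi&=\nab\Xb\cdot\psi,& r\pr_u\int_Sh&=\int_S(\Db h+h\tr\Xb).
\end{aligned}
\end{equation}
The commutators are written schematically, and they vanish on functions.

\subsection{Renormalized Bianchi equations}
\begin{df}
We set
\begin{gather*}
f:=(\Kc,\curl\eta),\qquad\fb:=(\Kc,\curl\etab),\qquad p:=\PP X,\qquad\pb:=\PP\Zb,\\
\mu:=\Kc-\sdiv\eta,\qquad\mub:=\Kc-\sdiv\etab,\qquad\varkappa:=\Delta\om-\sdiv\BB X.
\end{gather*}
We denote by $E$ and $\Eb$ any expressions of the form
\begin{align}
E&=\big(\Om^m\Gag+\Om^m\etab\cdot\etab+\Gag\cdot\Ga\big)^{(2)}+\big(\Om^m\Ga\cdot(\nab\etab,\Kc)\big)^{(1)},\label{defE}\\
\Eb&=\big(\Om^m\Ga+\Om^m\etab\cdot\etab+\Om^m\Gab\cdot\Ga\big)^{(2)}+\big(\Om^m\Kc\cdot(1,\Gab,\etab)\big)^{(1)}.\label{defEb}
\end{align}
\end{df}
Since $\curl\etab=-\curl\eta$, we have $|\nab^jf|=|\nab^j\fb|$ for all $j$. It will be essential that the term $\Gag\cdot\Ga$ in \eqref{defE} carries no power of $\Om$.
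\begin{prop}\label{bianchi}
We have the two pairs of equations
\begin{equation}\label{pairs}
\begin{aligned}
\Db p&=\Om^2\Delta f+\Eb,&\qquad D\nab f&=\nab p+E,\\
D\pb&=\Om\Delta\fb+E,&\Db\nab\fb&=\Om\nab\pb+\Eb,
\end{aligned}
\end{equation}
and the transport equations
\begin{equation}\label{trans}
\Db\big(\varkappa,\om,\fb,\nab^{\le1}\mub,\nab^{\le2}\yb\big)=\Eb,\qquad D\big(\nab^{\le1}\mu,\nab^{\le2}\log\Om\big)=E.
\end{equation}
\end{prop}
\begin{proof}
We use $\nab\Om^m=\frac m2\Om^m(\eta+\etab)$ throughout. By \eqref{eqga} and \eqref{comm}, $[\Db,\PP]X=(\Om\Zb\cdot X)^{(2)}$ and $[D,\PP]\Zb=(X\cdot\Zb)^{(2)}$. The equations for $p$ and $\pb$ follow by applying $\PP$ to \eqref{eqX} and \eqref{eqZ}, and using \eqref{PS} with $(h,\xi)=(\Om^2,\eta)$ and $(h,\xi)=(\Om,\etab)$.

From \eqref{eqK} and the curl of \eqref{eqeta} we get
\begin{align*}
Df&=p+(\K X)^{(0)}+\big(\etab+X\cdot(\eta,\etab)\big)^{(1)},\\
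\Db\fb&=\PP\Xb+(\K\Xb)^{(0)}+\big(\eta+\Xb\cdot(\eta,\etab)\big)^{(1)}.
\end{align*}
Here $\PP\Xb=\Om\pb+(\nab\Om\cdot\Zb)^{(1)}$. This gives the equations for $\nab f$, $\nab\fb$ and $\fb$.

When we subtract the divergence of \eqref{eqeta} from \eqref{eqK}, the terms $\sdiv\BB X$ and $\sdiv\BB\Xb$ cancel. So $D\mu$ and $\Db\mub$ are given by the last two formulas without their first terms.

The Laplacian of \eqref{eqom} gives $\Db\Delta\om=\Om^2\Delta\Kc+\Eb$. Subtracting the first component of the equation for $p$, we obtain the equation for $\varkappa$. The equations for $\om$, $\yb$ and $\log\Om$ follow directly from \eqref{eqom}, \eqref{eqy}, $D\log\Om=\om$ and \eqref{comm}.
\end{proof}

\subsection{Sobolev inequalities and elliptic estimates}
We call $(S,\ga)$ \emph{$A$--round} if $A^{-1}\mathring\ga\le\ga\le A\mathring\ga$ under some diffeomorphism with the unit sphere $(\mathbb S^2,\mathring\ga)$. In this subsection all spheres are $A$--round, and constants depend on $A$ and on the numbers of derivatives and factors.

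The scalar Sobolev and Poincar\'e inequalities hold on such spheres. Applying the former to powers of $|\psi|$, we obtain for all tensors and all integers $l\ge1$
\begin{equation}\label{sob}
\begin{gathered}
\|\psi\|_{L^{2l}}\les\|\psi\|_0^{1/l}\|\psi\|_1^{1-1/l},\qquad\|\psi\|_{L^6}^3\les\|\psi\|_{L^4}^2\|\psi\|_1,\\
\|\psi\|_{L^\infty}+\|\psi\|_1\les\|\psi\|_*\les\|\psi\|_1^{1/2}\|\psi\|_2^{1/2}.
\end{gathered}
\end{equation}
Integration by parts gives the interpolation inequality $\|\psi\|_j^2\les\|\psi\|_{j-1}\|\psi\|_{j+1}$.
\begin{lem}\label{prod}
Let $n\ge\max(l,1)$. Then $\|(\psi_1\cdots\psi_d\,\phi_1\cdots\phi_l)^{(n-l)}\|_0$ is bounded, up to a constant, by the sum of the products in which one factor is taken in its \emph{high norm}, $\|\psi_i\|_n$ or $\|\phi_i\|_{n-1}$, and all others in their \emph{low norms}, $\|\psi_i\|_*$ or $\|\phi_i\|_0$. Moreover,
\begin{equation}\label{prod1}
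\|(\psi_1\cdots\psi_d\,\phi)^{(1)}\|_0\les\|\psi_1\|_*\cdots\|\psi_d\|_*\|\phi\|_1.
\end{equation}
\end{lem}
\begin{proof}
If $l=0$ and no factor is differentiated, the first claim is clear. Otherwise we estimate each undifferentiated $\psi_i$ in $L^\infty$, and for each differentiated one we regard $\nab\psi_i$ as a further factor $\phi$. This reduces the claim to $d=0$, where it is trivial for $l=1$.

Let $l\ge2$, and suppose that $\phi_i$ carries at most $j_i$ derivatives, where $\sum j_i=n-l$. By \eqref{sob} and interpolation,
\[
\|\nab^{\le j_i}\phi_i\|_{L^{2l}}\les\|\phi_i\|_0^{1-\sigma_i}\|\phi_i\|_{n-1}^{\sigma_i},\qquad\sigma_i=\frac{j_i+1-1/l}{n-1}.
\]
Since $\sum\sigma_i=1$, the inequalities of H\"older and Young give the claim. Finally, \eqref{prod1} follows from H\"older's inequality and \eqref{sob}.
\end{proof}
\begin{lem}\label{ell}
Assume that $\|\K\|_0\les1$, and let $n\ge2$. According as $\psi$ is a function, a $1$--form or a symmetric $2$--tensor, let $\mathcal H_n[\psi]$ denote
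\[
\|\Delta\psi\|_{n-2}+\|\psi\|_0,\qquad\|\nab d_1\psi\|_{n-2},\qquad\text{or}\qquad\|\PP\psi\|_{n-2}+\|\tr\psi\|_n.
\]
Then
\begin{equation}\label{elln}
\|\psi\|_n\les\mathcal H_n[\psi]+(1+\|\K\|_{n-2})\|\psi\|_*.
\end{equation}
If $\|\Kc\|_0$ is small enough in terms of $A$, then $\|\psi\|_2\les\mathcal H_2[\psi]$.
\end{lem}
\begin{proof}
For any tensor $\phi$, integration by parts gives
\[
\|\nab^2\phi\|_0^2\le\|\Delta\phi\|_0^2+C\int_S|\K|\big(|\nab\phi|^2+|\phi||\nab^2\phi|\big),
\]
and $\int|\K||\nab\phi|^2\les\|\phi\|_1\|\phi\|_2$ by \eqref{sob}. We take $\phi=\nab^j\psi$ and use $[\Delta,\nab^j]\psi=(\K\psi)^{(j)}$. This yields
\begin{equation}\label{boch}
\|\psi\|_n\les\|\Delta\psi\|_{n-2}+\|(\K\psi)^{(n-2)}\|_0+\|\psi\|_{n-1}.
\end{equation}
For a $1$--form $\xi$ and a traceless symmetric tensor $\widehat U$, the Hodge identities \cite[Section 2.2]{CK} express $\Delta\xi-\K\xi$ as a contraction of $\nab d_1\xi$, and $\Delta\widehat U-2\K\widehat U$ as a contraction of $\nab\sdiv\widehat U$. In integrated form,
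\begin{equation}\label{hodge}
\int_S\big(|\nab\xi|^2+\K|\xi|^2\big)=\int_S|d_1\xi|^2,\qquad\int_S\big(|\nab\widehat U|^2+2\K|\widehat U|^2\big)=2\int_S|\sdiv\widehat U|^2.
\end{equation}
So for functions and $1$--forms, \eqref{boch} holds with $\mathcal H_n[\psi]$ in place of $\|\Delta\psi\|_{n-2}$.

The same is true for a symmetric tensor $U$. Indeed, $\sdiv\widehat U=\BB U+\frac12\nab\tr U$, and we estimate $\|\BB U\|_{n-1}$ by the case of $1$--forms if $n\ge3$, and by \eqref{hodge} and \eqref{sob} if $n=2$.

By Lemma \ref{prod}, $\|(\K\psi)^{(n-2)}\|_0\les\|\K\|_{n-2}\|\psi\|_*+\|\psi\|_{n-1}$. We absorb $\|\psi\|_{n-1}$ by interpolation and obtain \eqref{elln}.

For $n=2$, a further interpolation gives $\|\psi\|_2\les\mathcal H_2[\psi]+\|\psi\|_0$. If $\|\Kc\|_0$ is small, the left sides of \eqref{hodge} control $\|\xi\|_1^2$ and $\|\widehat U\|_1^2$. Also $\|d_1\xi\|_0\les\|\nab d_1\xi\|_0$, because $d_1\xi$ has mean zero. Hence $\|\psi\|_0\les\mathcal H_2[\psi]$.
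\end{proof}
\begin{lem}\label{trace}
If $D\psi=h_1+h_2$, then
\[
r\big|\pr_\ub\|\psi\|_*^2\big|\les\|\psi\|_2\|h_1\|_1+\|\psi\|_*\|h_2\|_*+\|X\|_*\|\psi\|_*^2.
\]
The same holds with $(\Db,\pr_u,\Xb)$ in place of $(D,\pr_\ub,X)$.
\end{lem}
\begin{proof}
We differentiate $\|\psi\|_*^4$ using \eqref{comm}. By \eqref{sob}, the contribution of $h_1$ is bounded by
\[
\|\nab^{\le1}\psi\|_{L^6}^3\|h_1\|_1\les\|\psi\|_*^2\|\psi\|_2\|h_1\|_1.
\]
The other terms are bounded by $\|\psi\|_*^3\|h_2\|_*+\|X\|_*\|\psi\|_*^4$. We then divide by $\|\psi\|_*^2$.
\end{proof}

\section{Main theorem}\label{secmain}
\subsection{Fundamental norms}
Our bootstrap regions are the sets $\kk=V(u_0,\ub_*)\cap\{t\le T\}$. For a function $h(u,\ub)$ on $\kk$, extended by zero, define
\begin{align*}
[h]_\out^2&:=\sup_{R,u}\frac1R\int_R^{2R}h^2\,d\ub,&[h]_{\out*}^2&:=\sup_R\frac1R\int_R^{2R}\sup_uh^2\,d\ub,\\
[h]_\inn^2&:=\sup_\ub\frac1\ub\int h^2\,du,&[h]_{\inn*}^2&:=\sup_R\frac1R\int\sup_{R\le\ub\le2R}h^2\,du,
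\end{align*}
and $[h]_\blk^2:=\sup_RR^{-2}\int_R^{2R}\!\int h^2\,du\,d\ub$. Since $|u|\le\ub$ on $\kk$, we have
\begin{equation}\label{mixed}
[h_1h_2]_\blk\les[h_1]_{\out*}[h_2]_\inn,\qquad[h_1h_2]_\blk\les[h_1]_{\inn*}[h_2]_\out,\qquad[1]_{\out*}+[z^{3/8}]_{\inn*}\les1.
\end{equation}
Each starred norm dominates the corresponding unstarred one.

\subsubsection{The flux norm $\mr$}
For $n\ge2$ we define on each sphere
\begin{align*}
G_n^2&:=\|(p,\varkappa,\om)\|_{n-2}^2+\|(\fb,\mub)\|_{n-1}^2+\|\yb\|_n^2,\\
F_n^2&:=\|\pb\|_{n-2}^2+\sum_{j=1}^{n-1}\|\Om\nab^jf\|_0^2+\|\mu\|_{n-1}^2+\|\log\Om\|_n^2.
\end{align*}
We write $G:=G_2$ and $F:=F_2$, and we set
\[
\mr:=[G]_\out+[F]_\inn.
\]
\subsubsection{The connection norm $\mo$}
We set
\[
\mo:=\sup_\kk\big(\|(y,\yb)\|_2+\|\etab\|_*+\|\Kc\|_0\big)+\big[\|\Gag\|_*\big]_{\out*}+\big[z^{1/8}\|\Gab\|_*\big]_{\inn*}+\big[\|\Xb\|_{L^\infty}\big]_\inn.
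\]
\subsubsection{The initial data norms $\II_n$}
On $\Si$ we have $r=w$, and all quantities are computed from \eqref{dict}. We set
\begin{align*}
\II_n:={}&\sup_{w\ge w_0}\big(\|(y,\yb,\log\Om)\|_n+\|\Kc\|_{n-2}+\|\etab\|_*\big)\\
&+\sup_{R\ge w_0}\left(\frac1R\int_R^{2R}\big(\|\Ga\|_n^2+\|\Kc\|_{n-1}^2\big)dw\right)^{1/2}.
\end{align*}
These norms contain no radial derivative of $\Ga$. The two shears and $\om$ enter only through the integral.

\subsection{Statement of the main theorem}
\begin{thm}[Main theorem]\label{main}
Let $A\ge1$, and let $\ep_0>0$ be small enough in terms of $A$. Consider a vacuum initial data set such that all the spheres $(S_w,\ga)$ are $A$--round and
\[
\II_2\le\ep_0.
\]
Then the following hold.
\begin{enumerate}
\item The maximal future development of $\Si_0\setminus K$ is the region $\{u<u_0,\ t\ge0\}$ of a smooth double null foliation. It extends smoothly to $u=u_0$, and the cones $C_u$ are future complete for all $u\le u_0$.
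\item In this whole region, with constants depending only on $A$,
\[
\mo+\mr\les\ep_0,\qquad|\log\Om|\les\ep_0(1+\log z).
\]
In particular $|r\Om\tr_{\slashed g}\chi-2|+|r\Om^{-1}\tr_{\slashed g}\chib+2|\les\ep_0$.
\end{enumerate}
\end{thm}

\subsection{Main intermediate results}
Put $\ep:=\ep_0^{2/3}$. In the next two theorems, the data are as in Theorem \ref{main} and a smooth solution is given on $\kk$.
\begin{thm}\label{M1}
If $\mo+\mr\le\ep$, then $\mr\les\ep_0$.
\end{thm}
\begin{thm}\label{M2}
If $\mo+\mr\le\ep$, then $\mo\les\ep_0$.
\end{thm}
The third result is a continuation criterion, which needs no smallness. Let $\ub_1>|u_0|$ and $u_0\le u_1<|u_0|$, and consider
\[
\VV:=\{|u_0|\le\ub\le\ub_1,\ -\ub\le u\le u_1,\ t<T\}.
\]
The case $u_1>u_0$ is used only in Section \ref{secex}. In that case we assume that $K$ is a ball, and that the data are Euclidean with $w=|x|$ on a neighbourhood of $K$. The solution and its foliation are then the Minkowskian ones near $\{\ub=|u_0|\}$.
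\begin{thm}\label{M3}
Let a smooth solution be given on $\VV$. Assume that its spheres are $B$--round and that
\begin{equation}\label{low}
\sup_\VV\big(\|(\log\Om,\yb,\etab)\|_*+\|\K\|_0\big)+\int\sup_u\|\Gag\|_*^2\,d\ub+\int\sup_\ub\|\Gab\|_*^2\,du\le B.
\end{equation}
Then, for every $n\ge2$,
\begin{equation}\label{high}
\sup_\VV\big(\|(y,\yb,\log\Om)\|_n+\|\K\|_{n-2}\big)+\sup_u\int\|\Gag\|_n^2\,d\ub+\sup_\ub\int\|\Gab\|_n^2\,du\le C.
\end{equation}
The constant depends only on $n$, on $B$, on upper and lower bounds for $r$ in $\VV$, and on a bound for the norm $\II_n$ of the part $\{w\le2\ub_1\}$ of the data. Moreover, the solution and its foliation extend smoothly to the closure of $\VV$.
\end{thm}

\subsection{Proof of the main theorem}\label{ssecproof}
We use local existence in the following form. The level sets of $t$ are spacelike. Suppose that the solution is smooth up to a compact slice $\{t=T\}$, including its boundary. We extend the data for the reduced equations across that boundary and apply \cite{cb}. The result solves \eqref{EVE} for a short time in the closed domain of dependence of the slice. The foliation is continued along its null generators.

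\begin{proof}[Proof of Theorem \ref{main}]
Fix $\ub_*>|u_0|$. On a smooth solution, $\mo+\mr$ is continuous in $T$, and it is $O(\ep_0)$ at $T=0$. Let $T_*$ be the supremum of the times $T\le\ub_*+u_0$ for which a smooth solution with $\mo+\mr\le\ep$ exists on $\kk$. By Theorems \ref{M1} and \ref{M2}, $\mo+\mr\les\ep_0$ for all $T<T_*$.

Together with Lemma \ref{lapse} below, this gives the hypotheses of Theorem \ref{M3}, with $u_1=u_0$, $\ub_1=\ub_*$ and some finite $B$. So the solution is smooth up to $t=T_*$. Local existence and continuity then force $T_*=\ub_*+u_0$. Since $\ub_*$ is arbitrary, the solution exists on $\{u\le u_0,\ t\ge0\}$, and $\mo+\mr\les\ep_0$ there.

Integrating $D\log\Om=\om$ over dyadic intervals gives $|\log\Om|\les\ep_0(1+\log z)$. The affine length $\int\Om^2d\ub$ of every generator of $C_u$ is therefore infinite.

It remains to check maximality. The functions $u$ and $\ub$ are monotone along causal curves, and the sets $V(u,\ub)$ are compact. Hence $\{u<u_0,\ t\ge0\}$ is a globally hyperbolic future development of $\Si_0\setminus K$. Suppose that a timelike curve from $\Si_0\setminus K$ first leaves it at a point $P$ of the maximal development. The set $J^-(P)\cap(\Si_0\setminus K)$ is compact. For every point of the curve before $P$, with coordinates $(u,\ub)$, this set meets both $S_{2|u|}$ and $S_{2\ub}$. So the curve stays in a compact set $V(u_1,\ub_1)$ with $u_1<u_0$, which is a contradiction.
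\end{proof}

\begin{proof}[Proof of Theorem \ref{rough}]
Take $w=|x|$ and $\tau=\log w$. For $(1,2)$--asymptotically flat data of size $\ep_0$, \eqref{dict} gives $\II_2\les\ep_0$ directly, and the spheres are $2$--round.

Suppose now that $\JJ\le\ep_0$. On each unit interval of $\tau$, the components of $g-e$ are $O(\ep_0)$ in $H^1_\tau H^3(\mathbb S^2)\cap L^2_\tau H^4(\mathbb S^2)$, and those of $wk$ are $O(\ep_0)$ in $L^2_\tau H^3(\mathbb S^2)$. In particular $a-1$ and $\ga-\mathring\ga$ are $O(\ep_0)$ in $H^3$ on every sphere. So the spheres are $2$--round, and the norms $\|\cdot\|_n$ with $n\le3$ are equivalent to the standard ones. By \eqref{dict},
\[
\|\log\Om\|_3+\|\Kc\|_1\les\ep_0,\qquad\int_\tau^{\tau+1}\big(\|\Ga\|_3^2+\|\Kc\|_2^2\big)d\tau'\les\ep_0^2.
\]

It remains to bound $\psi:=(y,\yb,\etab)$ on every sphere. The operator $\frac12(D-\Db)=w\mathcal L_{aN}$ is tangent to $\Si$. Proposition \ref{nulls}, applied in a local development, shows that $D\psi$ and $\Db\psi$ both have the form $\Om^m(\Ga^{(1)}+\Kc+\Ga\cdot\Ga)$. Hence
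\[
\Big|\frac{d}{d\tau}\|\psi\|_2\Big|\les\|\Ga\|_3+\|\Kc\|_2+\|\Ga\|_2^2.
\]
Both the mean and the total variation of $\|\psi\|_2$ on a unit interval are thus $O(\ep_0)$. Therefore $\II_2\les\ep_0$, and Theorem \ref{main} applies.
\end{proof}

\section{Bootstrap assumption and first consequences}\label{secboot}
In Sections \ref{secboot}--\ref{sectra} we assume that
\begin{equation}\label{boot}
\mo+\mr\le\ep\qquad\text{on }\kk.
\end{equation}
Constants depend only on $A$. We denote by $\La$ any factor $(1+\log z)^Cz^{C\ep}$, where $C$ may increase finitely many times in the course of the proof. For small $\ep$ we always have $1\le\La\les z^{1/8}$. We also put
\[
\fa:=\ep+\|\Gag\|_*,\qquad\fbb:=\ep+\|\Gab\|_*,\qquad\text{so that}\qquad[\fa]_{\out*}+[z^{1/8}\fbb]_{\inn*}\les\ep.
\]
\subsection{The metric and the connection}
\begin{lem}\label{lapse}
All spheres of $\kk$ are $2A$--round, and
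\begin{gather}
\|(\om,\etab,\yb)\|_2+\|\Kc\|_1\les G,\qquad\|X\|_2\les G+\|y\|_2,\label{good}\\
\|\log\Om\|_2\les\ep\La,\qquad\|\Om^m-1\|_2\les\La\|\log\Om\|_2,\label{Om}\\
\|\Gab\|_2\les F+G+\ep\La,\qquad\|\Gab\|_2\les\La(F+\|\yb\|_2).\label{bad}
\end{gather}
\end{lem}
\begin{proof}
By \eqref{boot}, $\int r^{-1}\|\Xb\|_{L^\infty}du\le\ep$ on each incoming cone. Integrating $\Db\ga=2\Xb$ from $\Si$ gives the first claim. Since $\|\Kc\|_0\le\ep$, the last statement of Lemma \ref{ell} applies. It gives \eqref{good}, because $\Delta\om$, $d_1\etab$ and $\PP X$ are linear combinations of the components of $\varkappa$, $p$, $\mub$ and $\fb$.

Summing over dyadic intervals, we have on each outgoing cone
\[
\int_{|u|}^\ub(\fa+G)\frac{d\ub'}{r}\les\ep(1+\log z).
\]
Hence $|\log\Om|\les\ep(1+\log z)$, and so $\Om^m\les\La$. By \eqref{comm} and \eqref{good},
\[
r\pr_\ub\|\log\Om\|_2\les G+\fa\|\log\Om\|_2.
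\]
Gr\"onwall's inequality gives the first bound in \eqref{Om}, and the chain rule gives the second.

For \eqref{bad}, Lemma \ref{ell} gives
\[
\|\eta\|_2\les\|\nab\mu\|_0+\|\nab f\|_0,\qquad\|\Zb\|_2\les\|\pb\|_0+\|\tr\Zb\|_2.
\]
Here $\|\nab f\|_0\les\min(G,\La F)$. Since $\tr\Zb=\Om\yb+2(\Om^{-1}-\Om)$, we also have
\[
\|\tr\Zb\|_2\les\La\big(\|\yb\|_2+\|\log\Om\|_2\big).
\]
The right side is bounded both by $\ep\La$ and by $\La(\|\yb\|_2+F)$.
\end{proof}

\subsection{The error terms}
\begin{lem}\label{errors}
We have
\begin{align}
\|E\|_0&\les G+\|y\|_2+\La(\fa+\fbb)(G+\ep)+\fa F,\label{estE}\\
\|\Eb\|_0&\les\La(F+G+\|y\|_2)+\La\fbb(F+G+\ep)+\La\fa(F+\ep).\label{estEb}
\end{align}
\end{lem}
\begin{proof}
We use Lemmas \ref{prod} and \ref{lapse}, together with $\|y\|_2\le\ep$, $\|\etab\|_*\le\ep$ and $\|\yb\|_2\le\min(G,\ep)$. For the terms of \eqref{defE},
\begin{align*}
\|(\Om^m\Gag)^{(2)}\|_0&\les(1+\ep\La)(G+\|y\|_2),\\
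\|(\Om^m\etab\cdot\etab)^{(2)}\|_0&\les\ep\La G,\\
\|(\Gag\cdot\Ga)^{(2)}\|_0&\les\fa(F+G+\ep\La)+(\fa+\fbb)(G+\ep),\\
\|(\Om^m\Ga\cdot(\nab\etab,\Kc))^{(1)}\|_0&\les\La(\fa+\fbb)G.
\end{align*}
The third line uses the first bound in \eqref{bad}, and the fourth uses \eqref{prod1}. This proves \eqref{estE}.

For the remaining terms of \eqref{defEb}, we use the second bound in \eqref{bad} and again \eqref{prod1}:
\begin{align*}
\|(\Om^m\Ga)^{(2)}\|_0&\les\La(F+G+\|y\|_2),\\
\|(\Om^m\Gab\cdot\Ga)^{(2)}\|_0&\les\La\fbb(F+G+\ep)+\La(\fa+\fbb)(F+\ep),\\
\|(\Om^m\Kc\cdot(1,\Gab,\etab))^{(1)}\|_0&\les\La(1+\fbb)G.
\end{align*}
This proves \eqref{estEb}.
\end{proof}
All cubic terms in the energy estimate will be bounded by
\[
\NN:=\La\fbb(G+\ep)(F+G+\ep)+\fa(F+\ep)\big(F+\La(G+\ep)\big).
\]
\begin{lem}\label{cubic}
For every $R>0$ we have $\int_R^{2R}\!\int\NN\,du\,d\ub\les\ep^3R^2$.
\end{lem}
\begin{proof}
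By \eqref{mixed} and \eqref{boot},
\[
[\La\fbb(G+\ep)]_\blk+[\fa(F+\ep)]_\blk\les\ep^2,\qquad[F]_\blk+[\La(G+\ep)]_\blk\les\ep.
\]
The claim follows from the Cauchy--Schwarz inequality.
\end{proof}

\section{Hyperbolic estimates (proof of Theorem \ref{M1})}\label{sechyp}
\subsection{The energy inequality}
\begin{prop}\label{energy}
There are positive constants $M$ and $\lambda$ such that $\widetilde F^2:=F^2+M\|y\|_2^2$ satisfies
\begin{equation}\label{diffin}
\pr_uG^2+\pr_\ub\widetilde F^2\le\frac1\ub\left(\frac12\widetilde F^2+\frac\lambda2z^{1/2}G^2+C\NN\right).
\end{equation}
\end{prop}
\begin{proof}
We compute $r(\pr_uG^2+\pr_\ub F^2)$ from \eqref{comm}, \eqref{pairs} and \eqref{trans}. There are four kinds of terms.

\emph{Principal terms.} Integration by parts on the sphere gives
\begin{align*}
\int_S\Om^2\big(p\cdot\Delta f+\nab f\cdot\nab p\big)&=-\int_S\nab^A(\Om^2)\,p\cdot\nab_Af=O(\La\fbb G^2),\\
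\int_S\Om\big(\pb\cdot\Delta\fb+\nab\fb\cdot\nab\pb\big)&=-\int_S\nab^A\Om\ \pb\cdot\nab_A\fb=O(\La\fbb FG).
\end{align*}

\emph{Variation of the norms.} Differentiating $\ga$, its area form, and the factor $\Om^2$ in $F^2$ contributes $O(\La\fbb G^2+\fa F^2)$. Here we use $D\Om^2=2\om\Om^2$.

\emph{Errors in the $\Db$ equations.} By \eqref{estEb}, these contribute at most
\[
CG\|\Eb\|_0\les\La G(F+G+\|y\|_2)+\NN.
\]

\emph{Errors in the $D$ equations.} These contribute at most $C(F+\|\Om^2\nab f\|_0)\|E\|_0$, and we have $\|\Om^2\nab f\|_0\les\La\min(F,G)$. We use the bound $\La F$ against the term $\La(\fa+\fbb)(G+\ep)$ of \eqref{estE}, and the bound $\La G$ against the other terms. The contribution is then bounded by
\[
F\|y\|_2+\La G(F+G+\|y\|_2)+\NN.
\]

Adding the four contributions and using Young's inequality, we find a constant $M$ such that
\begin{equation}\label{step1}
r(\pr_uG^2+\pr_\ub F^2)\le\tfrac12F^2+M\|y\|_2^2+Cz^{1/2}G^2+C\NN.
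\end{equation}

Next, \eqref{eqy} and \eqref{comm} give $D\nab^jy=-\nab^jy+4\nab^j\om+(\Gag\cdot\Gag)^{(2)}$ for $j\le2$. By \eqref{good} and $\|y\|_2\le\ep$,
\begin{equation}\label{damp}
r\pr_\ub\|y\|_2^2\le-2\|y\|_2^2+C\|y\|_2\big(G+(G+\|y\|_2)^2\big)\le-\|y\|_2^2+CG^2.
\end{equation}
We add $M$ times \eqref{damp} to \eqref{step1}. The resulting right side is nonnegative and $r\ge\ub$, so \eqref{diffin} follows.
\end{proof}

\subsection{The weighted estimate}
Let
\[
W:=\ub^{-1/2}\exp\big(\lambda z^{-1/2}\big).
\]
Since $z\ge1$, we have $W\simeq\ub^{-1/2}$. Moreover,
\[
\pr_uW=-\frac{\lambda z^{1/2}}{2\ub}W,\qquad\pr_\ub W\le-\frac{1}{2\ub}W.
\]
Hence \eqref{diffin} implies
\[
\pr_u(WG^2)+\pr_\ub(W\widetilde F^2)\les\ub^{-3/2}\NN.
\]
We integrate this over the triangle $V(u,\ub)$, where $(u,\ub)\in\kk$. We split the triangle into the parts $R\le\ub'\le2R$, with $R=2^{-j}\ub$ and $j\ge1$.

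On $\Si$ we have $G+\widetilde F\les\|\Ga\|_2+\|\Kc\|_1+\|\log\Om\|_2$. So each part contributes $O(\ep_0^2R^{1/2})$ to the initial term. By Lemma \ref{cubic}, it contributes $O(\ep^3R^{1/2})$ to the right side. Since $\ep^3=\ep_0^2$, summing the geometric series gives
\[
\int_{|u|}^\ub(WG^2)(u,\ub')\,d\ub'+\int_{-\ub}^u(W\widetilde F^2)(u',\ub)\,du'\les\ep_0^2\,\ub^{1/2}.
\]
In both integrals $W\ge\ub^{-1/2}$. Therefore
\begin{equation}\label{flux}
\int_{|u|}^\ub G^2(u,\ub')\,d\ub'+\int_{-\ub}^uF^2(u',\ub)\,du'\les\ep_0^2\,\ub.
\end{equation}
Thus $\mr\les\ep_0$, and Theorem \ref{M1} is proved.

\section{Transport estimates (proof of Theorem \ref{M2})}\label{sectra}
\subsection{Estimates on each sphere}
\begin{prop}\label{pointwise}
We have $\|(y,\yb)\|_2+\|\Kc\|_0+\|\etab\|_*\les\ep_0$ on $\kk$.
\end{prop}
\begin{proof}
By \eqref{damp}, $\pr_\ub(r\|y\|_2^2)\les G^2$. Integrating from $\Si$ and using \eqref{flux}, we get $\|y\|_2\les\ep_0$.

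By \eqref{eqy}, \eqref{comm} and \eqref{bad},
\[
r\pr_u\|\yb\|_2\les\La(1+\fbb)(F+\|\yb\|_2).
\]
We have $[\La(1+\fbb)]_\inn\les1$ and $[F]_\inn\les\ep_0$. The inequalities of Cauchy--Schwarz and Gr\"onwall then give $\|\yb\|_2\les\ep_0$. Lemma \ref{lapse} now yields
\begin{equation}\label{improved}
\|\Gag\|_2+\|\Kc\|_1\les G+\ep_0,\qquad\|\Gab\|_2+\|\Xb\|_2\les\La(F+\ep_0).
\end{equation}

By \eqref{eqK}, $r\pr_u\|\Kc\|_0\les\|\Xb\|_2$. Since $\int r^{-1}\La(F+\ep_0)\,du\les\ep_0$, we get $\|\Kc\|_0\les\ep_0$.

Finally, $D\etab=2\nab\om-\BB X-(2+y)\etab$, so $\|D\etab\|_1\les G+\ep_0$. Lemma \ref{trace} and $\|\etab\|_*\le\ep$ give
\[
\pr_\ub(r\|\etab\|_*^2)\les(G+\ep_0)^2.
\]
By \eqref{flux}, $\|\etab\|_*\les\ep_0$.
\end{proof}

\subsection{Estimates for \texorpdfstring{$\Gag$ and $\Gab$}{the connection}}
\begin{prop}\label{maximal}
We have $\big[\|\Gag\|_*\big]_{\out*}+\big[z^{1/8}\|\Gab\|_*\big]_{\inn*}\les\ep_0$.
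\end{prop}
\begin{proof}
The components $\etab$ and $\yb$ are covered by Proposition \ref{pointwise}. Every quadratic term in \eqref{eqX} and \eqref{eqom} has a factor $\Gab$ or $\etab$. By \eqref{prod1} and \eqref{improved},
\[
\|\Db(X,\om)\|_1\les\La(1+\fbb)(F+G+\ep_0).
\]
Lemma \ref{trace} then gives
\[
r\pr_u\|(X,\om)\|_*^2\les\La(1+\fbb)(G+\ep_0)(F+G+\ep_0).
\]
We integrate from $\Si$, take the supremum in $u$, and average over $R\le\ub\le2R$. By \eqref{mixed},
\[
\big[\|(X,\om)\|_*\big]_{\out*}^2\les\ep_0^2+[\La(1+\fbb)(G+\ep_0)]_\blk\,[F+G+\ep_0]_\blk\les\ep_0^2.
\]

By \eqref{eqeta} and \eqref{eqZ}, $D\Gab=h_1+\Gag\cdot\Gab$ with $\|h_1\|_1\les\La(G+\ep_0)$. Lemma \ref{trace} gives
\[
r\pr_\ub\|\Gab\|_*^2\les J:=\La(F+\ep_0)(G+\ep_0)+\fa\fbb^2.
\]
For every $R'>0$, \eqref{mixed} yields
\begin{align*}
\frac{1}{R'^2}\int_{R'}^{2R'}\!\!\int z^{1/4}J\,du\,d\ub&\les[F+\ep_0]_\blk\,[z^{3/8}(G+\ep_0)]_\blk+[\fa z^{1/8}\fbb]_\blk\,[z^{1/8}\fbb]_\blk\\
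&\les\ep_0^2+\ep^3.
\end{align*}
If $\ub\le2R$, then $z(u,\ub)\le(2R/\ub')\,z(u,\ub')$. We integrate from $\Si$, and we split both the initial term and the integral into the parts $R'\le\ub'\le2R'$, with $R'=2^{-j}R$ and $j\ge0$. This gives
\[
\int\sup_{R\le\ub\le2R}z^{1/4}\|\Gab\|_*^2\,du\les\sum_{R'}\Big(\frac{R}{R'}\Big)^{1/4}R'\ep_0^2\les R\ep_0^2.\qedhere
\]
\end{proof}
Since $\|\Xb\|_{L^\infty}\les z^{1/8}\|\Zb\|_*$, the last term of $\mo$ is also $O(\ep_0)$. This proves Theorem \ref{M2}.

\section{Continuation criterion (proof of Theorem \ref{M3})}\label{seccont}
In this section, constants may depend on the quantities listed in Theorem \ref{M3}. We now put
\[
\fa(\ub):=1+\sup_u\|\Gag\|_*,\qquad\fbb(u):=1+\sup_\ub\|\Gab\|_*.
\]
These functions are square integrable by \eqref{low}. Fix $n\ge2$ and set
\[
\Pi:=1+\|y\|_n+\|\yb\|_n+\|\log\Om\|_n+\|\K\|_{n-2},\qquad\GG:=G_n+\fa\Pi,\qquad\FF:=F_n+\fbb\Pi.
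\]
\subsection{Angular derivatives}
By \eqref{low} and Lemma \ref{prod}, $\|\Om^m\|_*\les1$ and $\|\Om^m\|_n+\|\tr\Zb\|_n\les\Pi$. Hence \eqref{elln} gives
\[
\|\Gag\|_n+\|\K\|_{n-1}\les\GG,\qquad\|\Gab\|_n\les\FF.
\]
We apply Lemma \ref{prod} to \eqref{defE} and \eqref{defEb}, treating $\nab\etab$ and $\Kc$ as factors of type $\phi$. The low norms of $\Gag$ and $\Gab$ are at most $\fa$ and $\fbb$. Those of $\Om^m$, $\etab$, $\nab\etab$ and $\Kc$ are bounded. We obtain
\begin{equation}\label{errn}
\|E^{(n-2)}\|_0\les\fa(\FF+\GG)+\fbb\GG,\qquad\|\Eb^{(n-2)}\|_0\les\fbb(\FF+\GG)+\fa\FF.
\end{equation}

Now apply $\nab^j$, with $j\le n-2$, to \eqref{pairs} and \eqref{trans}. The commutators with $D$, with $\Db$ and with the powers of $\Om$ have the form $E^{(j)}$ in the $D$ equations, and $\Eb^{(j)}$ in the $\Db$ equations. The only other new terms are $[\nab^j,\Delta]f=(\K f)^{(j)}$ and its analogue for $\fb$. By Lemma \ref{prod}, they are $O(\GG)$ in $L^2$.

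The principal terms cancel as in Proposition \ref{energy}, with $\nab^j(p,f,\pb,\fb)$ in place of $(p,f,\pb,\fb)$. Therefore \eqref{errn} gives
\begin{equation}\label{enn}
\pr_uG_n^2+\pr_\ub F_n^2\les(\fa\FF+\fbb\GG)(\FF+\GG)\le(\fa\FF+\fbb\GG)^2.
\end{equation}
In the same way, \eqref{eqK}, \eqref{eqy}, $D\log\Om=\om$ and Lemma \ref{prod} give
\begin{equation}\label{ptn}
\pr_\ub\big(\|y\|_n+\|\log\Om\|_n+\|\K\|_{n-2}\big)\les\fa\GG,\qquad\pr_u\|\yb\|_n\les\fbb\FF.
\end{equation}

Let $0<\sigma<1$. We divide the ranges of $\ub$ and $u$ into $O(1/\sigma)$ intervals on which $\int\fa^2d\ub\le\sigma$ and $\int\fbb^2du\le\sigma$, respectively. Consider one of the resulting rectangles, intersected with $\VV\cap\{t\le T'\}$ for some $T'<T$. On this set define the finite quantity
\[
\mathcal Z:=\sup\Pi+\sup_u\|G_n\|_{L^2(d\ub)}+\sup_\ub\|F_n\|_{L^2(du)}.
\]
Then
\[
\iint(\fa\FF+\fbb\GG)^2\,du\,d\ub\les\sigma\mathcal Z^2,\qquad\int\fa\GG\,d\ub+\int\fbb\FF\,du\les\sigma^{1/2}\mathcal Z.
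\]
Integrating \eqref{enn} and \eqref{ptn}, we find $\mathcal Z\les\mathcal Z_-+\sigma^{1/2}\mathcal Z$. Here $\mathcal Z_-$ is the contribution of the past boundary. That boundary lies in earlier rectangles, in $\Si$, or in the Minkowskian cone $\{\ub=|u_0|\}$.

For small $\sigma$ we get $\mathcal Z\les\mathcal Z_-$. Induction over the rectangles gives a bound independent of $T'$, which proves \eqref{high}.

\subsection{All derivatives}
Bounds may now depend on any norm of the smooth data. By \eqref{high} and the first equation in \eqref{eqeta}, all the norms $\|\eta\|_n$ are bounded. Hence so are all the norms $\|\etab\|_n$.

The equations \eqref{eqX} and \eqref{eqom} are linear transport equations for $(X,\om)$, and \eqref{eqZ} is one for $\Zb$. By \eqref{high}, their coefficients and sources are integrable along the relevant cones in every norm $\|\cdot\|_n$. Thus all angular derivatives of $\Ga$ are bounded. The same holds for $\omb:=\Db\log\Om$, which obeys the conjugate of \eqref{eqom}.

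Choose angular coordinates which are constant along $\Lb$. Then $\Lb=\pr_u$ and $L=\pr_\ub+b$, where
\begin{equation}\label{shift}
\pr_ub=[\Lb,L]=2r^{-2}\Om^2(\eta-\etab)^\sharp.
\end{equation}
By \eqref{eqga} and \eqref{shift}, all angular coordinate derivatives of $\ga$, $\ga^{-1}$ and $b$ are bounded.

We now argue by induction on the number of derivatives in $(u,\ub)$, allowing any number of angular derivatives. The structure equations express the following in terms of the unknowns and their angular derivatives:
\begin{itemize}
\item both null derivatives of $(\ga,\Om,\eta,\etab)$;
\item the $\pr_u$ derivative of $(X,\om,b)$;
\item the $\pr_\ub$ derivative of $(\Zb,\omb)$.
\end{itemize}
So if all derivatives with at most $j$ null directions are bounded, it remains to bound $\pr_\ub^{j+1}(X,\om,b)$ and $\pr_u^{j+1}(\Zb,\omb)$. These solve linear transport equations along $\Lb$ and $L$, whose coefficients and sources have just been bounded. Hence all derivatives of the metric are bounded on $\VV$, and the metric extends smoothly and nondegenerately to the closure. This proves Theorem \ref{M3}.

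\section{Examples (proof of Theorems \ref{collapse} and \ref{below})}\label{secex}
\subsection{Time symmetric data with prescribed shear}
We use the parabolic method of Bartnik \cite{Bar}; see also \cite{SmW}. Let $w=|x|$ and $\tau=\log w$, and let a dot denote $\pr_\tau$.

Let $U(\tau)$ be a smooth family of symmetric traceless endomorphisms of $(T\mathbb S^2,\mathring\ga)$, which vanishes for $\tau\le0$. Assume that
\begin{equation}\label{hypU}
\sup_\tau\left(\|U\|_{H^8}^2+\int_\tau^{\tau+1}\|\dot U\|_{H^8}^2\right)\les\ep_1^2,\qquad\ep_1\ll1.
\end{equation}
Define $\psi$, vanishing for $\tau\le0$, by
\[
\ddot\psi+2\dot\psi+\psi=-\tfrac14\varrho,\qquad\varrho:=\tfrac14\tr\big((e^{-2U}\pr_\tau e^{2U})^2\big).
\]
The fundamental solution of this equation decays exponentially, so $\|(\psi,\dot\psi)\|_{H^8}\les\ep_1^2$. We put
\[
\ga:=e^{2\psi}\mathring\ga(e^{2U}\cdot,\cdot),\qquad g:=a^2dw^2+w^2\ga,\qquad k:=0.
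\]
\begin{lem}\label{data}
There is a smooth function $a$, equal to $1$ until $U$ first becomes nonzero, such that $\Scal(g)=0$ and $\|a-1\|_{H^6}+\|\dot a\|_{H^4}\les\ep_1$ for all $\tau$. The resulting data are complete, and $\JJ+\II_4\les\ep_1$.
\end{lem}
\begin{proof}
By \eqref{dict}, $X=-\Xb=\frac12\dot\ga$. Hence $y=2\dot\psi$ and $|X|^2=\varrho+\frac12y^2$. The mean curvature of $S_w$ is $H=(2+y)/(aw)$, and
\[
\Scal(g)=2w^{-2}\big(\K-a^{-1}\Delta a\big)-2N(H)-H^2-|\theta|_g^2.
\]
So $\Scal(g)=0$ is equivalent to
\[
(2+y)\dot a=a^2\Delta a-\K a^3+\big(1+\dot y+2y+\tfrac12y^2+\tfrac12|X|^2\big)a.
\]
By the choice of $\psi$, the last bracket equals $1-2\psi+3\dot\psi^2$. Thus $\phi:=a-1$ has to solve
\[
2\dot\phi=\mathring\Delta\phi-2\phi+h,\qquad\|h\|_{H^5}\les\ep_1+(\ep_1+\|\phi\|_{H^6})\|\phi\|_{H^7},
\]
where the bound holds as long as $\|\phi\|_{H^6}$ is small. In that regime the $H^6$ energy estimate gives
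\[
\pr_\tau\|\phi\|_{H^6}^2\le-c\|\phi\|_{H^7}^2+C\ep_1^2.
\]
So the solution with zero data is global and smooth, and $\|\phi\|_{H^6}\les\ep_1$. The bound for $\dot a$ follows from the equation.

The metric $g$ is uniformly equivalent to $e$, hence complete. The bounds for $\JJ$ and $\II_4$ follow from \eqref{hypU} and \eqref{dict}, which gives $\eta=\etab=\nab\log a$ and $\om=\dot a/a$.
\end{proof}

\subsection{Proof of Theorem \ref{collapse}}
Fix a smooth family $\Theta(s)$ of symmetric traceless endomorphisms, compactly supported in $0<s<1$, such that
\begin{equation}\label{profile}
\int_0^1|\pr_s\Theta(s,\vartheta)|^2ds\ge1\qquad\text{for all }\vartheta\in\mathbb S^2.
\end{equation}
To obtain one, take finitely many tensors without a common zero and switch them on and off in turn. For $0<\de_j<1$ put
\[
U(\tau):=\ep_1\sum_{j\ge0}\de_j^{1/2}\,\Theta\Big(\frac{\tau-j}{\de_j}\Big).
\]
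Then \eqref{hypU} holds uniformly in the $\de_j$. We fix $\ep_1$ so small that Lemma \ref{data} gives $\JJ\le\ep_0$.

\emph{Step 1: growth of the curvature.} The shape operator of $S_w$ is $(aw)^{-1}(\mathrm{Id}+\ga^{-1}X)$. In the $j$-th shell, the Riccati equation therefore gives
\[
w^2\,|\mathrm{Riem}(\cdot,N,\cdot,N)|_g=\ep_1a^{-2}\de_j^{-3/2}|\pr_s^2\Theta|+O(\de_j^{-1}).
\]
Statement 1 follows if $\de_j\to0$ fast enough.

\emph{Step 2: evolution of the first shell.} The data on $\{w\le e^{\de_0}\}$ depend only on $\de:=\de_0$. We take
\[
w_0=1,\qquad\ub_1=\tfrac12e^\de,\qquad r_1:=\tfrac18\ep_1^2,\qquad u_1=\tfrac12-r_1.
\]
Then $r_1\le r\le3$ on $\VV$. On the initial shell, $\|(X,\Zb)\|_2\les\de^{-1/2}$, while $\|(\log\Om,\eta,\etab,\om,\yb,\K)\|_3\les1$.

We claim that for small $\de$ the solution exists for all $T$, that is, up to $S(u_1,\ub_1)$. Suppose that the hypotheses of Theorem \ref{M3} hold up to time $T$, with some constant $B$. Below, $C$ is independent of $B$, $T$ and $\de$, and $o(1)$ tends to zero with $\de$ for fixed $B$, uniformly in $T$.

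By \eqref{high} with $n=4$, $\|(y,\yb)\|_4$ is bounded uniformly in $\de$. Since the range of $\ub$ has length $O(\de)$, we also have $\int\|\Gag\|_4\,d\ub=o(1)$ on each outgoing cone.

We integrate the $D$ equations along these cones. The metric $\ga$ changes by a factor $1+o(1)$. Each of the norms $\|(\log\Om,\eta,\etab)\|_3$, $\|\Kc\|_2$ and $\|\Zb\|_2$ is at most twice its initial value, plus $o(1)$. The initial values vanish for $u\ge-\frac12$, and the remaining values of $u$ fill an interval of length $O(\de)$. Hence the spheres are $C$--round, and
\begin{equation}\label{slab}
\|(\log\Om,\eta,\etab)\|_3+\|\K\|_2+\int\sup_\ub\|\Zb\|_2^2\,du\le C,\qquad\int\sup_\ub\|\Zb\|_2\,du=o(1).
\end{equation}

We next integrate the $\Db$ equations, using \eqref{slab}. Equation \eqref{eqy} gives $\|\yb\|_2\le C$. Equations \eqref{eqX} and \eqref{eqom}, which are linear in $(X,\om)$, then give $\|(X,\om)\|_2\le C\de^{-1/2}$.

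So the hypotheses of Theorem \ref{M3} hold with a constant $B_0$ which does not depend on $B$. We take $B=2B_0$ and then $\de$ small. The continuity argument of Section \ref{ssecproof} proves the claim.

\emph{Step 3: the trapped sphere.} Extend $\vartheta$ from $\Si$ by $\Lb\vartheta=0$. By \eqref{eqX}, \eqref{slab} and the bound for $y$, the tensor $X$ changes by $o(\de^{-1/2})$ along each incoming generator. The metric $\ga$ changes by $o(1)$. Therefore
\[
|X|^2(u_1,\ub,\vartheta)=\ep_1^2\de^{-1}\Big(\big|\pr_s\Theta\big(\de^{-1}\log(2\ub),\vartheta\big)\big|^2+o(1)\Big).
\]
The shift $b$ vanishes on $\Si$ and is bounded by \eqref{shift}. So $\vartheta$ changes by $O(\de)$ along the generators of $C_{u_1}$. On this cone, $\Om=1+o(1)$, $r=r_1+o(1)$ and $\Xb=o(1)$. In particular $\tr\chib<0$ there.

By \eqref{eqy},
\[
D\big(\Om^{-2}(2+y)\big)=-\Om^{-2}(y+|X|^2).
\]
We integrate this along $C_{u_1}$ and use \eqref{profile}. On $S(u_1,\ub_1)$ we find
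\[
\Om^{-2}(2+y)\le2-\frac{\ep_1^2}{2r_1}+o(1)=-2+o(1).
\]
So this sphere is trapped for small $\de$. The same is true of the nearby spheres in the interior of $\VV$, which lie in the maximal development. Penrose's theorem \cite{Pen} gives future null incompleteness. This proves Theorem \ref{collapse}.

\subsection{Proof of Theorem \ref{below}}
We start from the examples of Beig and \'O Murchadha \cite{BOM,BOM2}, taken time symmetric and conformally flat near infinity. They provide a smooth metric $g_0$ on $\mathbb R^3$ with
\[
\Scal(g_0)=0,\qquad|\pr^l(g_0-e)|\le C_l\langle x\rangle^{-1-l},
\]
which contains an embedded sphere $S_0$ of negative outward mean curvature.

For $j\ge j_0$, with $j_0$ large, put
\[
d_j:=\exp(2^j),\qquad x_j:=(d_j,0,0),\qquad\ell_j:=2^{-j}d_j=\frac{d_j}{\log d_j}.
\]
Let $0\le\kappa\le1$ be a smooth cutoff which equals $1$ on $B_{1/4}$ and is supported in $B_{1/2}$. In Cartesian components, define
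\[
\widetilde g(x):=e+\sum_{j\ge j_0}\kappa\Big(\frac{x-x_j}{d_j}\Big)\,(g_0-e)\Big(\frac{x-x_j}{\ell_j}\Big).
\]
The terms have disjoint supports. So $\widetilde g$ is uniformly equivalent to $e$, independently of $j_0$, and it satisfies the bounds in statement 1. Its scalar curvature is supported in the annuli $d_j/4\le|x-x_j|\le d_j/2$, where
\[
|\pr^l\Scal(\widetilde g)|\les2^{-j}d_j^{-2-l}.
\]

By uniform ellipticity, the Green function of $\Delta_{\widetilde g}$ is $O(|x-x'|^{-1})$; see \cite{LSW}. We have
\[
\int\frac{|\Scal(\widetilde g)|(x')}{|x-x'|}\,dx'\les\nu(x):=\sum_{j\ge j_0}2^{-j}\min\Big(1,\frac{d_j}{|x|}\Big).
\]
The function $\nu$ is uniformly small and tends to zero at infinity. A Neumann series therefore gives a smooth positive solution of
\[
8\Delta_{\widetilde g}\phi=\Scal(\widetilde g)\,\phi,\qquad|\phi-1|\les\nu.
\]
The metric $g:=\phi^4\widetilde g$ is scalar flat. Interior elliptic estimates on balls of radius comparable to $|x|/\log|x|$ give
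\begin{equation}\label{phider}
\pr^l(\phi-1)=o\big((\log|x|)^l|x|^{-l}\big)\qquad\text{as }|x|\to\infty.
\end{equation}
This proves statement 1.

The $j$-th term of $\widetilde g$ contributes $O(\ell_j)=o(d_j)$ to the integral in \eqref{defJ} with $I=0$. By Caccioppoli's inequality, $\phi-1$ contributes $o(R)$. This proves statement 2.

By \eqref{phider}, the components $g_{ik}(x_j+\ell_j\,\cdot)$ converge to those of $g_0$, smoothly on compact sets. So for large $j$ the sphere $S_j:=x_j+\ell_jS_0$ has negative outward mean curvature, and the ball which it bounds lies outside any given compact set $K$.

Suppose that a foliation $\{S_w\}$ of $\mathbb R^3\setminus K$ generates smooth complete outgoing cones. By the Raychaudhuri equation, a negative expansion would produce a focal point in finite affine time. Since $k=0$, every $S_w$ thus has nonnegative mean curvature. The function $w$ attains its maximum over the closed ball bounded by $S_j$ at a point of $S_j$. There $S_j$ touches a leaf from the inside, so its mean curvature is at least that of the leaf. This contradiction proves statement 3, and with it Theorem \ref{below}.

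\end{document}
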